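\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\def\qed{\hfill$\square$\medskip}

\begin{document}
\begin{center}
{\Large\bf Stability of trains of solitary water waves\\ with strong surface tension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip0.5cm
\noindent{\bf Abstract.} When the Bond number exceeds $1/3$, the two-dimensional water wave equations have solitary waves of depression, which move either to the right or to the left. Mielke showed that one such wave is orbitally stable, conditionally on an a priori bound on the free surface. We prove the stability in the energy space of ordered trains made of any number of these waves, moving in both directions. The estimate is linear in the size of the perturbation, holds on the whole lifespan of the solution, and requires no a priori bound.

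\section{Introduction}

The irrotational motion of a two-dimensional perfect fluid over a flat bottom, under gravity and surface tension, is governed by the water wave system (WW),
\begin{equation}\label{WW}
\eta_t=\phi_y-\eta_x\phi_x,\qquad \psi_t=-\eta+\beta\,\partial_xF'(\eta_x)-\cN\qquad\text{on } y=\eta(t,x).
\end{equation}
The fluid fills $\Omega=\Omega_\eta=\{(x,y):-1<y<\eta(t,x)\}$. The velocity potential $\phi$ is harmonic in $\Omega$, satisfies $\phi_y=0$ on $y=-1$, and has trace $\psi$ on the free surface. We have set
$$
F(r)=\sqrt{1+r^2}-1,\qquad \cN=\Bigl(\tfrac12\phi_x^2-\tfrac12\phi_y^2+\eta_x\phi_x\phi_y\Bigr)\Big|_{y=\eta}.
$$
The depth and the gravity are equal to one, and the Bond number $\beta$ satisfies $\beta>1/3$ throughout. The energy and the momentum
\begin{equation}\label{HI}
H=\frac12\iint_\Omega|\nabla\phi|^2+\int_\R\Bigl(\frac12\eta^2+\beta F(\eta_x)\Bigr)\quad\text{and}\quad I=\int_\R\eta\,\psi_x
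\end{equation}
are conserved, and (WW) has the Hamiltonian form $\eta_t=\delta H/\delta\psi$, $\psi_t=-\delta H/\delta\eta$ (see \cite{Za}, \cite{BO}).

Solitary waves of speed $c$ are critical points of $\cS_c=H-cI$. Amick and Kirchg\"assner \cite{AK} constructed them for $|c|$ slightly less than $1$. Mielke \cite{Mi} proved their orbital stability by adapting the theory of \cite{GSS}, and Buffoni \cite{Bu} gave an approach by minimization. For extensions to rotational and two-layer flows, see \cite{GW}, \cite{CW} and \cite{SWZ}. These results concern one wave. They are also conditional: the solution is assumed to stay bounded in a norm that the energy does not control. Ming, Rousset and Tzvetkov \cite{MRT} constructed solutions of (WW) that converge to a sum of solitary waves as $t\to+\infty$. To our knowledge the stability of such sums has remained open, even in the conditional sense.

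For model equations, the stability of trains goes back to Martel, Merle and Tsai \cite{MMT}. It rests on the almost monotonicity of a conserved quantity localized to one side of a moving point. B\'ethuel, Gravejat and Smets \cite{BGS} used the momentum for this purpose in the Gross--Pitaevskii equation, whose solitons are, like ours, slower than all linear waves. El Dika and Molinet \cite{EM} treated trains of Camassa--Holm antipeakons and peakons. They localize a linear combination of two functionals, with a coefficient such that the term of the flux which cannot be estimated has a favorable sign.

In this paper we carry that idea over to the full water wave problem. The flux of the localized momentum has no sign. We add to the momentum a multiple $\lambda$ of a nonlocal virial functional. For $2/3<\lambda<1$, all the terms of the new flux that cannot be treated as errors at the level of the energy are positive. The multiplier identities behind this computation are known. They appear in various forms in \cite{BO}, \cite{Al} and \cite{AZ}, and in the work of Alazard, Ifrim and Tataru \cite{AIT1}, \cite{AIT2}, who used the momentum flux to prove Morawetz inequalities for zero or small surface tension under a uniform smallness assumption.

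We now describe the setting. A \emph{state} is a pair $u=(\eta,\phi)$ such that $\eta\in H^1\cap W^{1,\infty}(\R)$, $\inf\eta>-1$, $\phi$ is Lipschitz on $\Omega_\eta$, $\nabla\phi\in L^2(\Omega_\eta)$ and $\psi_x\in L^2(\R)$. We do not require $\phi$ to be harmonic. The functionals \eqref{HI} are defined on states, and so is the energy density
$$
e(x)=\int_{-1}^{\eta(x)}|\nabla\phi|^2\,dy+\eta^2+F(\eta_x).
$$
We denote by $Y([0,T[)$ the set of solutions of (WW) such that $\inf_x\eta(t,x)>-1$ for each $t$ and
$$
(\eta,\psi_x)\in C\bigl([0,T[;H^{s+1/2}(\R)\times H^{s-1}(\R)\bigr)\quad\text{for some } s>5/2 .
$$
For the local Cauchy theory, see \cite{ABZ} and \cite{La}. For these solutions $\nabla\phi(t)\in H^2(\Omega)$, and $\eta_t,\psi_t$ are continuous in time with values in $H^1$. This regularity only serves to justify identities. None of our constants depends on it.

The facts on solitary waves that we use are due to Amick and Kirchg\"assner \cite{AK} and to Mielke \cite{Mi} (see also \cite{RT} and \cite{MRT}).

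\begin{theorem}[\cite{AK}, \cite{Mi}]\label{known}
There exist $c_*\in\,]0,1[$ and a $C^1$ family of nontrivial solitary waves $Q_c=(\eta_c,\phi_c)$, $c_*<|c|<1$, with $Q_{-c}=(\eta_c,-\phi_c)$, such that:
\begin{enumerate}
\item[(i)] $Q_c$ is smooth, $\eta_c>-1$, and $\eta_c$, $\nabla\phi_c$ and their derivatives decay exponentially as $|x|\to\infty$.
\item[(ii)] The Hessian $\mathcal A_c$ at $\eta_c$ of $\eta\mapsto\min_\phi\cS_c(\eta,\phi)$ is self-adjoint in $L^2(\R)$ with form domain $H^1(\R)$. It has one simple negative eigenvalue, its kernel is $\R\eta_c'$, and the rest of its spectrum is positive and bounded away from $0$.
\item[(iii)] $\frac{d}{dc}I(Q_c)<0$.
\end{enumerate}
\end{theorem}

We fix a smooth extension of $\phi_c$ to $\{y\ge-1\}$ whose first and second derivatives decay exponentially in $x$, uniformly in $y$. Given speeds $c_1,\dots,c_N$ and $X=(x_1,\dots,x_N)\in\R^N$, we set
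$$
\eta_X=\sum_{j=1}^N\eta_{c_j}(x-x_j),\qquad \phi_X=\sum_{j=1}^N\phi_{c_j}(x-x_j,y).
$$
The distance from a state $u$ to this train is measured by the energy of the difference:
\begin{equation}\label{dist}
d(u,X)^2=\iint_{\Omega_\eta}|\nabla(\phi-\phi_X)|^2+\int_\R(\eta-\eta_X)^2+F(\eta_x-\eta_X').
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $N\ge1$ and let $c_1<\dots<c_N$ be speeds of arbitrary signs with $c_*<|c_j|<1$. There exist $A,\gamma,\delta_0,L_0>0$ with the following property. Let $u\in Y([0,T[)$, $0<T\le\infty$, satisfy
\begin{equation}\label{ini}
d(u(0),Z)\le\delta\le\delta_0
\end{equation}
for some $Z\in\R^N$ with $z_j-z_{j-1}\ge L\ge L_0$. Then there is a $C^1$ map $X:[0,T[\,\to\R^N$ such that
\begin{equation}\label{concl}
d(u(t),X(t))+\sum_{j=1}^N|\dot x_j(t)-c_j|\le A(\delta+e^{-\gamma L}),\qquad\forall t\in[0,T[ .
\end{equation}
Moreover, the energy between two consecutive waves is integrable in time: for $j=2,\dots,N$ and $m_j^0(t)=\frac12\bigl(z_{j-1}+z_j+(c_{j-1}+c_j)t\bigr)$,
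\begin{equation}\label{decay}
\int_0^T\int_{|x-m_j^0(t)|\le1}e(t,x)\,dx\,dt\le A(\delta+e^{-\gamma L})^2 .
\end{equation}
\end{theorem}

\begin{rem}
We do not prove that $T=\infty$, and we do not prove asymptotic stability. The constants are independent of $T$, and no bound is assumed on the slope, the curvature or the velocity. Thus \eqref{concl} holds up to the time of a possible singularity. For $N=1$ this removes the a priori bound from the theorem of \cite{Mi}.
\end{rem}

\begin{rem}
The proof does not use the smallness of the waves. It applies to any solitary waves with $|c_j|<1$ that lie on $C^1$ families satisfying (i)--(iii).
\end{rem}

Our monotonicity formula also gives a Morawetz inequality for large surface tension, under the sole assumption that the conserved energy is small.

\begin{cor}\label{mor}
Let $|v|<1$. There exist $\ep_0,C>0$ such that every $u\in Y([0,T[)$ with $H\le\ep_0$ satisfies
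$$
\sup_{x_0\in\R}\int_0^T\int_{|x-x_0-vt|\le1}e(t,x)\,dx\,dt\le CH .
$$
\end{cor}

Section \ref{sketch} outlines the argument and Section \ref{proof} contains the proofs. There we first show that the waves move apart, then prove the monotonicity formula, and then establish the estimates around each wave. These are put together in Subsection \ref{end}.

\section{Sketch of the proof}\label{sketch}

Two ingredients are needed. The first is an inequality near a single wave, valid for arbitrarily steep surfaces. It is proved in Subsection \ref{local}.

\begin{lem}\label{one}
Let $c_*<|c|<1$. There exist $\alpha_0,\kappa,C>0$ such that every state $u$ whose distance \eqref{dist} to $Q_c$ is $d\le\alpha_0$ satisfies
\begin{equation}\label{up}
|I(u)-I(Q_c)|\le Cd,\qquad|\cS_c(u)-\cS_c(Q_c)|\le Cd^2,
\end{equation}
\begin{equation}\label{low}
\cS_c(u)-\cS_c(Q_c)\ge\kappa d^2-C\bigl(I(u)-I(Q_c)\bigr)^2-C\Bigl(\int(\eta-\eta_c)\eta_c'\Bigr)^2 .
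\end{equation}
\end{lem}

Since $H$ and $I$ are conserved, this gives the case $N=1$. For a train, let $\cM_j$ be the momentum to the right of a point moving between the waves $j-1$ and $j$, so that the $j$th wave carries the momentum $I_j=\cM_j-\cM_{j+1}$. Abel summation gives
\begin{equation}\label{abel}
H-\sum_{j=1}^Nc_jI_j=H-c_1I-\sum_{j=2}^N(c_j-c_{j-1})\cM_j .
\end{equation}
As in \cite{MMT}, \cite{EM} and \cite{BGS}, stability will follow if each $\cM_j$ is almost nondecreasing.

The second ingredient is a definition of $\cM_j$ for which this is true. For a slowly increasing step $\chi=\chi(x-vt)$ and an even kernel $b$ of integral one, consider
$$
\int\chi\,\eta\psi_x+\lambda\int\chi'\,\eta\,(\psi-b*\psi).
$$
Its time derivative contains two contributions that the energy does not allow us to approximate by quadratic forms on a flat strip. They come from a thin layer under the surface and from the steep parts of the surface. Their densities are $\chi'$ times
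$$
\Bigl(1+\frac\lambda2\Bigr)\phi_x^2+\Bigl(\frac{3\lambda}2-1\Bigr)\phi_y^2
\quad\text{and}\quad
\beta\Bigl(1-\frac1{\sqrt{1+\eta_x^2}}+\frac{(1-\lambda)\eta_x^2}{\sqrt{1+\eta_x^2}}\Bigr).
$$
For $2/3<\lambda<1$ both dominate the corresponding part of the energy, and we take $\lambda=3/4$. What remains is, up to small errors, a quadratic form with constant coefficients. With $b(x)=\frac34e^{-3|x|/2}$, this form is positive for all $|v|<1$ and all $\beta>1/3$. To separate the steep parts of the surface from the rest, we replace $\eta$ by its largest minorant with a small Lipschitz constant. The same device yields Lemma \ref{one}.

\section{Stability of multi-solitons}\label{proof}

We shall often use that $F(r)$ is comparable to $\min(r^2,|r|)$ and that $F(r+r')\le2F(r)+2F(r')$. From $\|\zeta\|_\infty^2\le\int|\zeta\zeta_x|$ and $|r|\lesssim\sqrt{F(r)}+F(r)$ we get
\begin{equation}\label{sup}
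\|\zeta\|_\infty\lesssim d\qquad\text{if }\int\zeta^2+F(\zeta_x)\le d^2\le1 .
\end{equation}
Unless otherwise stated, constants depend only on $\beta$ and the speeds. The exponent $\gamma>0$ may decrease finitely many times.

Let $u$ be as in Theorem \ref{main}, and write $\eta_j=\eta_{c_j}(\cdot-x_j)$. We determine $X(t)$ by
\begin{equation}\label{orth}
\int\bigl(\eta(t)-\eta_{X(t)}\bigr)\,\eta_j'=0,\qquad j=1,\dots,N .
\end{equation}
When $x_j-x_{j-1}\ge L/4$, the Jacobian matrix of these conditions with respect to $X$ is ${\rm diag}(\|\eta_j'\|_2^2)+O(\|\eta-\eta_X\|_2+e^{-\gamma L})$. The implicit function theorem thus gives $X(0)=Z+O(\delta)$, and continues it as a $C^1$ function as long as $d(t):=d(u(t),X(t))$ is small and the $x_j$ remain separated. The function $d$ is continuous and $d(0)\lesssim\delta$.

By continuity, it is enough to find a small $\alpha>0$ such that, for $\delta_0$ small and $L_0$ large, the assumption
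\begin{equation}\label{boot}
d(t)\le\alpha,\qquad x_j(t)-x_{j-1}(t)\ge L/2\qquad\text{on }[0,t_0]
\end{equation}
implies
\begin{equation}\label{goal}
d(t_0)\le C(\delta+e^{-\gamma L}),\qquad x_j(t_0)-x_{j-1}(t_0)\ge3L/4,
\end{equation}
with $C$ independent of $t_0$, $\delta$ and $L$. We assume \eqref{boot} from now on. By \eqref{sup}, there is a fixed $\mu\in\,]0,1[$ such that, on $[0,t_0]$,
\begin{equation}\label{mu}
\mu\le1+\eta\le1/\mu,\qquad H\le1/\mu .
\end{equation}

\subsection{Control of the distance between the solitary waves}

Green's formula and the first equation in \eqref{WW} give
\begin{equation}\label{green}
\int\xi(x,\eta)\,\eta_t\,dx=\iint_\Omega\nabla\phi\cdot\nabla\xi,\qquad\xi\in H^1(\Omega).
\end{equation}
For $j=2,\dots,N$ and $|s|\le L/8$ we set
$$
v_j=\frac{c_{j-1}+c_j}2,\qquad m_j(t)=m_j^0(t)+s,\qquad\sigma=\frac14\min_j(c_j-c_{j-1}).
$$
The shift $s$ will be chosen at the very end. All estimates are uniform in $s$.

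\begin{lem}\label{modul}
For $\alpha,\delta_0$ small and $L_0$ large, we have on $[0,t_0]$
\begin{equation}\label{speed}
|\dot x_j-c_j|\lesssim d(t)+e^{-\gamma L},\qquad x_j-x_{j-1}\ge3L/4,
\end{equation}
\begin{equation}\label{gap}
x_{j-1}+L/4+\sigma t\le m_j\le x_j-L/4-\sigma t,
\end{equation}
\begin{equation}\label{flat}
|\eta(t,x)|\lesssim\alpha+e^{-\gamma L}\qquad\text{for }|x-m_j(t)|\le L/8+\sigma t .
\end{equation}
\end{lem}
{\it Proof.} We differentiate \eqref{orth} and use \eqref{green} with $\xi=\eta_j'$. This gives
$$
\iint_\Omega\phi_x\eta_j''+\sum_i\dot x_i\int\eta_i'\eta_j'-\dot x_j\int(\eta-\eta_X)\eta_j''=0 .
$$
The first integral differs by $O(d+e^{-\gamma L})$ from its value for the $j$th solitary wave alone. By \eqref{green} again, that value is $-c_j\|\eta_j'\|_2^2$. The bound on $\dot x_j-c_j$ follows. In particular $|\dot x_j-c_j|\le\sigma$, which yields the rest of \eqref{speed} and \eqref{gap}. Finally, \eqref{flat} follows from \eqref{gap}, \eqref{sup} and the decay of the $\eta_j$. \qed

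\subsection{Monotonicity property}

We begin with a one-dimensional form of the classical Lipschitz truncation. For $0<\ell\le1$, let $F_\ell(r)=r^2$ if $|r|\le\ell$, and $F_\ell(r)=2\ell|r|-\ell^2$ otherwise. Then $F_\ell\lesssim F$ uniformly in $\ell$. Moreover, if $P\ge0$ and $P(r)=ar^2+O(|r|^3)$ for $|r|\le1$, then
\begin{equation}\label{huber}
aF_\ell(r)\le P(r)+C\sqrt\ell\,F(r),\qquad r\in\R .
\end{equation}
Indeed, we use $F_\ell\le r^2$ for $|r|\le\sqrt\ell$, and $F_\ell\le2\ell|r|\lesssim\sqrt\ell F$ for $|r|\ge\sqrt\ell$.

\begin{lem}\label{trunc}
Let $\zeta$ be Lipschitz with $|\zeta|\le\nu$, and set
$$\zeta^\flat(x)=\inf_{x'}\bigl(\zeta(x')+\ell|x-x'|\bigr).$$
Then $\inf\zeta\le\zeta^\flat\le\zeta$ and $|\zeta^\flat_x|\le\ell$. For every weight $\omega>0$ with $|\omega'|\le M\omega$,
\begin{equation}\label{tr}
\max\Bigl(\int\omega(\zeta_x^\flat)^2,\ \frac{\ell^2}{2\nu}\int\omega(\zeta-\zeta^\flat)\Bigr)\le e^{4M\nu/\ell}\int\omega F_\ell(\zeta_x).
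\end{equation}
\end{lem}
{\it Proof.} The first assertions are clear. The infimum is attained at a point $x'$ with $|x-x'|\le2\nu/\ell$ and $\zeta^\flat(x')=\zeta(x')$. Hence each component $J=\,]a,a'[$ of $\{\zeta^\flat<\zeta\}$ has length at most $4\nu/\ell$, and on $J$
$$
\zeta^\flat(x)=\min\bigl(\zeta(a)+\ell(x-a),\ \zeta(a')+\ell(a'-x)\bigr).
$$
The two lines meet in $[a,a']$, because $|\zeta(a)-\zeta(a')|\le\ell|J|$. Since $\zeta\ge\zeta^\flat$ at the meeting point, $\int_J|\zeta_x|\ge\ell|J|$. As $F_\ell(r)\ge2\ell|r|-\ell^2$ for all $r$, we get $\int_JF_\ell(\zeta_x)\ge\ell^2|J|$.

On $J$, both $(\zeta^\flat_x)^2$ and $\ell^2(\zeta-\zeta^\flat)/2\nu$ are at most $\ell^2$, and $\sup_J\omega\le e^{4M\nu/\ell}\inf_J\omega$. Almost everywhere on $\{\zeta^\flat=\zeta\}$ we have $\zeta_x=\zeta_x^\flat$, so that $(\zeta^\flat_x)^2=F_\ell(\zeta_x)$. Summing these contributions gives \eqref{tr}. \qed

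For a state $u$, Lipschitz functions $-1\le\eta_-\le\eta_+\le\eta$, and a Lipschitz function $\Theta$ of class $H^1$ between their graphs, Stokes' formula reads
\begin{equation}\label{stokes}
\sum_\pm\pm\int\Theta(x,\eta_\pm)\,\partial_x\bigl[\phi(x,\eta_\pm)\bigr]dx=\iint_{\eta_-<y<\eta_+}(\Theta_y\phi_x-\Theta_x\phi_y).
\end{equation}
It shows that the energy controls the momentum locally.

\begin{lem}\label{mom}
Let $u$ be a state with $\mu\le1+\eta\le1/\mu$. Let $\omega>0$ be bounded with $|\omega'|\le\omega$, and let $|\theta|+|\theta'|\le\omega$. Then $|\int\theta\eta\psi_x|\le C_\mu\int\omega e$.
\end{lem}
{\it Proof.} Let $\eta^\flat$ be the truncation of $\eta$ with $\ell=1$, and set
\begin{equation}\label{Theta}
\Theta_0=y\ \text{ for }\eta^\flat\le y\le\eta,\qquad\Theta_0=\eta^\flat\frac{1+y}{1+\eta^\flat}\ \text{ for }-1\le y\le\eta^\flat .
\end{equation}
Then $\int_{-1}^\eta(\Theta_0^2+|\nabla\Theta_0|^2)dy\lesssim\eta^2+(\eta-\eta^\flat)+(\eta_x^\flat)^2$. Apply \eqref{stokes} in $\Omega$ with $\Theta=\theta\Theta_0$, and use the Cauchy--Schwarz inequality and \eqref{tr}. \qed

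For $0<\ell\le1/2$ we now set
$$
q(x)=\frac1{\cosh\ell x},\qquad g=q^2,\qquad\chi(x)=\frac{1+\tanh\ell x}2,\qquad b(x)=\frac34e^{-3|x|/2}.
$$
Thus $\chi'=\ell g/2$ and $|q'|\le\ell q$, and convolution by $b$ is the Fourier multiplier $\hat b(k)=9/(9+4k^2)$. Since $|q(x)/q(x')-1|\le e^{\ell|x-x'|}-1$, Young's inequality gives, for $B=b$ and $B=b'$,
\begin{equation}\label{comm}
\|q^{\pm1}B*(q^{\mp1}f)-B*f\|_2\le C\ell\|f\|_2 .
\end{equation}
Let $\bar\phi(x)$ be the mean of $\phi(x,\cdot)$ over $]-1,-1+\mu[$. Then $|\bar\phi_x|^2+\sup_y|\phi-\bar\phi|^2\lesssim e$, and
\begin{equation}\label{bar}
b*\psi_x=b*\bar\phi_x+b'*(\psi-\bar\phi),\qquad\bar\phi-b*\bar\phi=-\tfrac49\,b'*\bar\phi_x .
\end{equation}
Together with \eqref{comm}, this yields, uniformly in $\ell$,
\begin{equation}\label{poinc}
\int g\Bigl(|b*\psi_x|^2+\sup_y|\phi-b*\psi|^2\Bigr)\le C\int ge .
\end{equation}
Given $x_0$ and $v$, we define the corrected momentum
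\begin{equation}\label{M}
\cM(t)=\int\chi\,\eta\psi_x+\frac34\int\chi'\,\eta\,(\psi-b*\psi).
\end{equation}
Here, and until the end of the proof of Proposition \ref{mono}, the weights $\chi$, $q$ and $g$ are evaluated at $x-x_0-vt$.

\begin{pro}\label{mono}
Let $v_0,\mu\in\,]0,1[$. There exist $\ell\in\,]0,1/2]$ and $\kappa,C>0$, depending only on $\beta,v_0,\mu$, with the following property. Let $|v|\le v_0$ and $u\in Y([0,T[)$. Assume that, at some time $t$, \eqref{mu} holds and
$$
|\eta(t,x)|\le\ell^3\qquad\text{for }|x-x_0-vt|\le R,
$$
where $3\le R\le\infty$. Then, at that time,
\begin{equation}\label{monoest}
\frac{d\cM}{dt}\ge\kappa\int ge-Ce^{-\ell R}.
\end{equation}
\end{pro}

We first compute the derivative. Set $w=b*(g\eta)$ and
$$
\Phi(r)=1-\frac1{\sqrt{1+r^2}}+\frac14\,rF'(r).
$$
Note that $\Phi\ge F/4$ and $\Phi(r)=\frac34r^2+O(r^4)$.

\begin{lem}\label{ident}
We have $\frac2\ell\frac{d\cM}{dt}=J_1+\dots+J_5$, where
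\begin{align*}
J_1&=\iint_\Omega g\Bigl(\frac54\phi_x^2+\frac14\phi_y^2\Bigr)+\frac14\int g\eta\cN,\\
J_2&=-\frac34\iint_\Omega g\,\phi_x\,(b*\psi_x),\qquad J_3=-v\int g\eta\psi_x,\\
J_4&=\int\Bigl(\frac34w-\frac14g\eta\Bigr)\eta+\beta\int g\Phi(\eta_x)+\frac{3\beta}4\int w_xF'(\eta_x),\\
J_5&=\frac34\int w\cN+\frac34\iint_\Omega g'\phi_x(\phi-b*\psi)\\
&\qquad-\frac{3v}4\int g'\eta(\psi-b*\psi)+\frac\beta4\int g'\eta F'(\eta_x).
\end{align*}
\end{lem}
{\it Proof.} Let $G=2\chi/\ell$, so that $G'=g$. An integration by parts gives
$$
\frac d{dt}\int G\eta\psi_x=J_3+\int G(\eta_t\psi_x-\eta_x\psi_t)-\int g\eta\psi_t .
$$
The field $\bigl(\frac12(\phi_x^2-\phi_y^2),\phi_x\phi_y\bigr)$ is divergence free and tangent to the bottom. On the surface, its scalar product with $(-\eta_x,1)$ equals $\eta_t\psi_x+\eta_x\cN$. Moreover $\eta_x\partial_xF'(\eta_x)=\partial_x\bigl(1-(1+\eta_x^2)^{-1/2}\bigr)$. Hence
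$$
\int G(\eta_t\psi_x-\eta_x\psi_t)=\frac12\iint_\Omega g(\phi_x^2-\phi_y^2)-\frac12\int g\eta^2+\beta\int g\Bigl(1-\frac1{\sqrt{1+\eta_x^2}}\Bigr).
$$
Next, \eqref{green} with $\xi=g(\phi-b*\psi)$ gives
\begin{align*}
\frac d{dt}\int g\eta(\psi-b*\psi)={}&\iint_\Omega\Bigl(g|\nabla\phi|^2-g\phi_x(b*\psi_x)+g'\phi_x(\phi-b*\psi)\Bigr)\\
&+\int(g\eta-w)\psi_t-v\int g'\eta(\psi-b*\psi).
\end{align*}
Let $\xi_0=\frac14g\eta+\frac34w$. The terms of $\frac2\ell\frac{d\cM}{dt}$ that still contain $\psi_t$ add up to
$$
-\int\xi_0\psi_t=\int\xi_0(\eta+\cN)+\beta\int\partial_x\xi_0\,F'(\eta_x).
$$
Collecting the terms proves the lemma. \qed

The terms containing $\cN$ are handled by a Rellich identity. The field $\bigl(-\phi_x\phi_y,\frac12(\phi_x^2-\phi_y^2)\bigr)$ is also divergence free. Hence, for any bounded Lipschitz function $\xi$ that vanishes on the bottom,
\begin{equation}\label{rel}
\int\xi(x,\eta)\,\cN\,dx=\iint_\Omega\Bigl(\frac12\xi_y(\phi_x^2-\phi_y^2)-\xi_x\phi_x\phi_y\Bigr).
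\end{equation}
For a general bounded Lipschitz $\xi$, we apply this to $\xi\min(1,(1+y)/\mu)$ and get
\begin{equation}\label{rel2}
\Bigl|\int\xi(x,\eta)\,\cN\,dx\Bigr|\le C\iint_\Omega(|\xi|+|\nabla\xi|)|\nabla\phi|^2 .
\end{equation}

\noindent{\it Proof of Proposition \ref{mono}.} We may assume that $x_0+vt=0$. Set
$$\nu=\ell^3,\qquad h=1-\nu,\qquad E=\int ge .$$
In this proof $C$ is independent of $\ell$. We call a quantity \emph{negligible} if its absolute value is at most $o(1)E+C_\ell e^{-\ell R}$. Here $o(1)$ and $C_\ell$ depend only on $\ell,\beta,v_0,\mu$, and $o(1)\to0$ as $\ell\to0$. We write $\simeq$ for equality up to a negligible quantity.

A function is \emph{small} if the square of its $L^2$ norm is negligible. By Young's inequality, the scalar product of a small function with a function whose squared norm is at most $CE+C_\ell e^{-\ell R}$ is negligible.

\medskip\noindent{\it Step 1: new unknowns.} Let $p$ be the product of $q$ with a smooth cutoff which has values in $[0,1]$ and slope at most $2$, equals $1$ for $|x|\le R-2$, and vanishes for $|x|\ge R-1$. If $R=\infty$ we take $p=q$. Then $(q-p)f$ and $p'f$ are small whenever $f^2\le Ce$.

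Let $\eta^\flat$ be the truncation, with slope $\ell$, of $\max(-\nu,\min(\eta,\nu))$. This last function equals $\eta$ on the support of $p$. On the strip $\Pi=\R\times\,]-1,-\nu[$ and on $\R$ respectively, we define
$$
V=p\nabla\phi,\qquad\zeta=p\eta^\flat ,
$$
both being zero where $p=0$. By \eqref{tr},
\begin{equation}\label{s1}
\int p^2(\eta-\eta^\flat)\le C\ell E,\qquad\int g(\eta^\flat_x)^2\le(1+C\ell)\int gF_\ell(\eta_x)\le CE .
\end{equation}
Hence $q\eta-\zeta$ and $\zeta_x-p\eta_x^\flat$ are small, and $\|V\|_2^2+\|\zeta\|_{H^1}^2\le CE+C_\ell e^{-\ell R}$. By \eqref{s1} and \eqref{huber} with $P=\Phi$, the quantity
\begin{equation}\label{D}
D:=\int g\Phi(\eta_x)-\frac34\|\zeta_x\|_2^2
\end{equation}
is bounded from below by a negligible one.

We also need the operator
$$
\Gamma V=\frac1h\int_{-1}^{-\nu}\bigl(V_1+(1+y)\partial_xV_2\bigr)dy,
$$
which is bounded from $L^2(\Pi)^2$ to $H^{-1}(\R)$, uniformly in $\ell$. Let $\psi^\nu=\phi(\cdot,-\nu)$ on the support of $p$. Then
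\begin{equation}\label{trace}
\Gamma V-p\psi^\nu_x=\frac{p'}h\int_{-1}^{-\nu}(1+y)\phi_y\,dy\quad\text{is small.}
\end{equation}

\noindent{\it Step 2: the terms $J_5$ and $J_1$.} The hypothesis on $\eta$ gives
\begin{equation}\label{w}
|w|+|w_x|\le C\nu g+Ce^{-\ell R}.
\end{equation}
So $\int w\cN\simeq0$ by \eqref{rel2}. The other terms of $J_5$ are $O(\ell E)$, by \eqref{poinc}, $|g'|\le2\ell g$ and $(F')^2\lesssim F$. Thus $J_5\simeq0$.

By \eqref{rel2} with $\xi=(g-p^2)y$, we have $\int g\eta\cN\simeq\int p^2\eta\cN$. We compute the last integral by \eqref{rel}, taking $\xi=p^2y$ for $y\ge-\nu$ and $\xi=-\nu p^2(1+y)/h$ for $y\le-\nu$. The contribution of $\xi_x$ is negligible, and so is that of $\xi_y$ below $y=-\nu$. Therefore
\begin{equation}\label{J1}
J_1\simeq\iint_\Pi\Bigl(\frac54V_1^2+\frac14V_2^2\Bigr)+K,\qquad K:=\iint_{-\nu<y<\eta}p^2\Bigl(\frac{11}8\phi_x^2+\frac18\phi_y^2\Bigr).
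\end{equation}
The term $K$ need not be negligible, but it is nonnegative.

\medskip\noindent{\it Step 3: the terms $J_2$ and $J_3$.} By \eqref{bar} and \eqref{comm}, $q(b*\psi_x)$ differs by a small function from
$$
b*(p\bar\phi_x)+b'*\bigl(p(\psi-\bar\phi)\bigr)=b*\bigl(p\psi_x+p'(\psi-\bar\phi)\bigr),
$$
and hence from $b*(p\psi_x)$. On the support of $p$ we have $|\psi-\psi^\nu|^2\le2\nu e$, and
$$
p\psi_x=p\psi_x^\nu+\partial_x\bigl(p(\psi-\psi^\nu)\bigr)-p'(\psi-\psi^\nu).
$$
With \eqref{trace}, this shows that $q(b*\psi_x)-b*\Gamma V$ is small. Since the layer $-\nu<y<\eta$ has thickness at most $2\nu$ on the support of $p$, the function $q\int_{-1}^\eta\phi_x\,dy-\int_{-1}^{-\nu}V_1\,dy$ is small too. Thus
\begin{equation}\label{J2}
J_2\simeq-\frac34\iint_\Pi V_1\,(b*\Gamma V).
\end{equation}

By Lemma \ref{mom} with a constant weight, $\int(g-p^2)\eta\psi_x\simeq0$. We then apply \eqref{stokes} in the layer $-\nu<y<\eta$, with $\Theta=p^2\max(y,\eta^\flat)$. This function equals $p^2\eta$ on the upper boundary and $p\zeta$ on the lower one. By \eqref{s1},
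$$
\iint_{-\nu<y<\eta}\frac{|\nabla\Theta|^2}g\le\int p^2(\eta-\eta^\flat)+C\nu\int\Bigl(g(\eta_x^\flat)^2+(p')^2\bigl(\eta^2+(\eta^\flat)^2\bigr)\Bigr)\simeq0 .
$$
Hence $\int p^2\eta\psi_x\simeq\int\zeta\,p\psi_x^\nu$, and \eqref{trace} gives
\begin{equation}\label{J3}
J_3\simeq-v\langle\Gamma V,\zeta\rangle .
\end{equation}

\noindent{\it Step 4: the term $J_4$.} We have $|F'(r)-r|\le F(r)$ and $w_{xx}=\frac94(w-g\eta)$. So \eqref{w} gives
$$
\int w_xF'(\eta_x)\simeq\int w_x\eta_x=\frac94\int(g\eta-w)\eta .
$$
By \eqref{comm}, $w/q-b*\zeta$ is small. Hence $\int w\eta\simeq\int\zeta\,(b*\zeta)$, while $\int g\eta^2\simeq\int\zeta^2$. Since $\frac94(1-\hat b)=k^2\hat b$, Plancherel's formula gives
\begin{equation}\label{J4}
J_4\simeq\beta D+\int n(k)|\hat\zeta|^2dk,\qquad n=-\frac14+\frac34\hat b+\frac{3\beta}4k^2(1+\hat b),
\end{equation}
where $\hat\zeta$ is the unitary Fourier transform of $\zeta$. Altogether,
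\begin{equation}\label{sum}
\frac2\ell\frac{d\cM}{dt}\simeq\mathcal Q(V,\zeta)+K+\beta D,
\end{equation}
where
$$
\mathcal Q(V,\zeta)=\iint_\Pi\Bigl(\frac54V_1^2+\frac14V_2^2-\frac34V_1(b*\Gamma V)\Bigr)-v\langle\Gamma V,\zeta\rangle+\int n|\hat\zeta|^2 .
$$
This quadratic form is bounded on $L^2(\Pi)^2\times H^1(\R)$, uniformly in $\ell$.

\medskip\noindent{\it Step 5: positivity of $\mathcal Q$.} We have $V_2=0$ on the bottom, and
$${\rm div}\,V=p'\phi_x,\qquad\partial_xV_2-\partial_yV_1=p'\phi_y .$$
Solve $\Delta f_1=p'\phi_x$ in $\Pi$, with $f_1=0$ on the top and $\partial_yf_1=0$ on the bottom. Solve $\Delta f_2=p'\phi_y$ in $H_0^1(\Pi)$. By Poincar\'e's inequality, $\nabla f_1$ and $\nabla f_2$ are small. So
$$U=V-\nabla f_1-(-\partial_yf_2,\partial_xf_2)$$
satisfies $\mathcal Q(U,\zeta)\simeq\mathcal Q(V,\zeta)$ and $\|U\|_2^2\simeq\|V\|_2^2$. The field $U$ is divergence free, curl free and tangent to the bottom. Its Fourier transform in $x$ therefore has the form
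$$
\hat U(k,y)=\frac{a(k)}{\cosh kh}\bigl(\cosh k(1+y),\,-i\sinh k(1+y)\bigr).
$$
With $\tau=\tanh(kh)/k$, we find $\widehat{\Gamma U}=a$ and
$$
\int\hat U_1dy=\tau a,\quad\int|\hat U|^2dy=\tau|a|^2,\quad\int\bigl(|\hat U_1|^2-|\hat U_2|^2\bigr)dy=\frac{2kh}{\sinh2kh}\,\tau|a|^2 .
$$
Consequently
$$
\mathcal Q(U,\zeta)=\int\Bigl[\frac\tau2\Bigl(\frac{2kh}{\sinh2kh}+\frac{6k^2}{9+4k^2}\Bigr)|a|^2-v\,{\rm Re}\bigl(\bar a\hat\zeta\bigr)+n|\hat\zeta|^2\Bigr]dk .
$$
We claim that
\begin{equation}\label{symb}
\frac{2kh}{\sinh2kh}+\frac{6k^2}{9+4k^2}\ge1,\qquad n\ge\frac{1+\beta k^2}2,\qquad\tau(1+\beta k^2)\ge h .
\end{equation}

For the first inequality it suffices to take $h=1$, since $r/\sinh r$ decreases on $\R_+$. With $r=2|k|$, it then reads $(9-r^2/2)\sinh r\le9r+r^3$. The coefficient of $r^{2i+1}$ on the left is $(9-i(2i+1))/(2i+1)!$. It equals $9$ for $i=0$ and $1$ for $i=1$, and it is negative for $i\ge2$.

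The second inequality follows from
$$
n-\frac{1+\beta k^2}2=\frac{3(3\beta-1)k^2+\beta k^4}{9+4k^2}.
$$
The third follows from $\beta\ge h^2/3$ and from $(3+r^2)\sinh r\ge3r\cosh r$ for $r\ge0$. Here the coefficient of $r^{2i+1}$ in the difference is $4i(i-1)/(2i+1)!\ge0$.

The third inequality gives $|a\hat\zeta|\le\frac1{2\sqrt h}\bigl(\tau|a|^2+(1+\beta k^2)|\hat\zeta|^2\bigr)$. With the other two, we obtain
$$
\mathcal Q(U,\zeta)\ge\frac12\Bigl(1-\frac{v_0}{\sqrt h}\Bigr)\bigl(\|U\|_2^2+\|\zeta\|_2^2+\beta\|\zeta_x\|_2^2\bigr)\ge\kappa_0\bigl(\|U\|_2^2+\|\zeta\|_{H^1}^2\bigr)
$$
for all small $\ell$, with $\kappa_0\in\,]0,1/8]$ independent of $\ell$.

\medskip\noindent{\it Step 6: conclusion.} Recall that $D$ is bounded from below by a negligible quantity and that $\beta\ge\kappa_0$. Up to a negligible quantity, the right-hand side of \eqref{sum} is therefore at least
$$
\kappa_0\bigl(\|V\|_2^2+\|\zeta\|_{H^1}^2+D\bigr)+K\ge\kappa_0\Bigl(\iint_\Omega p^2|\nabla\phi|^2+\|\zeta\|_2^2+\frac14\int gF(\eta_x)\Bigr).
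$$
Hence $\frac2\ell\frac{d\cM}{dt}\ge(\kappa_0/4-o(1))E-C_\ell e^{-\ell R}$. Fixing $\ell$ small enough proves \eqref{monoest}. \qed

\noindent{\it Proof of Corollary \ref{mor}.} If $\ep_0$ is small, \eqref{sup} shows that Proposition \ref{mono} applies at all times, with $\mu=1/2$ and $R=\infty$. Lemma \ref{mom} and \eqref{poinc} give $|\cM|\lesssim H$. It remains to integrate \eqref{monoest} in time. \qed

We return to the train. We fix $\ell$ as in Proposition \ref{mono}, with $v_0=\max_j|c_j|$ and with $\mu$ from \eqref{mu}. For $j=2,\dots,N$, let $\cM_j$ be the functional \eqref{M} centered at $m_j(t)$, with weights $\chi_j$ and $g_j$. For $\alpha$ small and $L_0$ large, \eqref{flat} allows us to take $R=L/8+\sigma t$. Integrating in time, we get
\begin{equation}\label{Delta}
\Delta_j:=\cM_j(t_0)-\cM_j(0)\ge\kappa\int_0^{t_0}\!\!\int g_je\,dx\,dt-Ce^{-\gamma L}.
\end{equation}

\subsection{Localized estimates}\label{local}

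We first prove the inequality for one wave. We then cut the solution into $N$ states to which it applies.

\medskip\noindent{\it Proof of Lemma \ref{one}. Step 1: the Hessian.} To a state we associate the function $f(x,z)=\phi(x,-1+z(1+\eta(x)))$ on $\Pi_0=\R\times\,]0,1[$. In these variables the kinetic energy and the momentum are
$$
\mathcal K(\eta,f)=\frac12\iint_{\Pi_0}\Bigl((1+\eta)f_x^2-2z\eta_xf_xf_z+\frac{1+z^2\eta_x^2}{1+\eta}f_z^2\Bigr),
$$
$$
I(\eta,f)=\iint_{\Pi_0}(\eta f_x-z\eta_xf_z).
$$
The wave $Q_c=(\eta_c,f_c)$ is a critical point of $\cS_c$. The Hessian $\Lambda$ at this point is a bounded quadratic form in $W=(\zeta,f)$ for the norm $\|W\|^2=\|\zeta\|_{H^1}^2+\|\nabla f\|_2^2$. Completing the square in $f$ gives
$$
\Lambda(W)=\langle\mathcal A_c\zeta,\zeta\rangle+2\mathcal K(\eta_c,f-\mathcal T\zeta),
$$
where $\mathcal T$ is a bounded linear map.

Let $\zeta_-$ be the eigenfunction of $\mathcal A_c$ for the negative eigenvalue, normalized so that $W_-=(\zeta_-,\mathcal T\zeta_-)$ satisfies $\Lambda(W_-)=-1$. By (ii), $\Lambda$ is coercive on $\mathcal P=\{\zeta\perp\zeta_-,\ \zeta\perp\eta_c'\}$. This space is $\Lambda$-orthogonal to $W_-$, and $(\eta_c',\mathcal T\eta_c')$ lies in the kernel of $\Lambda$.

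Modulo this kernel element, write $\partial_cQ_c=a_0W_-+W_0$ with $W_0\in\mathcal P$. Differentiating $\cS_c'(Q_c)=0$ with respect to $c$ gives $\Lambda(\partial_cQ_c,\cdot)=I'(Q_c)$. So (iii) means that $\Lambda(W_0)<a_0^2$.

Suppose now that $\zeta\perp\eta_c'$ and $I'(Q_c)W=0$. Then $W=aW_-+W_1$, with $W_1\in\mathcal P$ and $aa_0=\Lambda(W_1,W_0)$. By the Cauchy--Schwarz inequality on $\mathcal P$, we have $a^2\le a_0^{-2}\Lambda(W_0)\Lambda(W_1)$. Thus, as in \cite{GSS}, $\Lambda(W)=\Lambda(W_1)-a^2\gtrsim\|W\|^2$. It follows that, for every $W$,
\begin{equation}\label{coer}
\Lambda(W)\ge\kappa_1\|W\|^2-C\bigl(I'(Q_c)W\bigr)^2-C\Bigl(\int\zeta\eta_c'\Bigr)^2 .
\end{equation}

\noindent{\it Step 2: truncation.} In the rest of this proof $\ell$ denotes a new small parameter, and the constants do not depend on it. Let $\zeta=\eta-\eta_c$. By \eqref{sup}, $|\zeta|\le\ell^3$ if $\alpha_0$ is small in terms of $\ell$. Let $\zeta^\flat$ be given by Lemma \ref{trunc}, and set
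$$
\eta^\flat=\eta_c+\zeta^\flat,\qquad u^\flat=(\eta^\flat,\phi|_{\Omega_{\eta^\flat}}),\qquad\mathcal O=\Omega_\eta\setminus\Omega_{\eta^\flat},\qquad\rho=\iint_{\mathcal O}|\nabla\phi|^2 .
$$
By \eqref{tr}, $|\mathcal O|=\int(\zeta-\zeta^\flat)\lesssim\ell d^2$ and $\|\zeta^\flat\|_{H^1}\lesssim d$. In particular $\rho\lesssim d^2$.

Let $W$ be the difference $u^\flat-Q_c$ in the variables of Step 1. The map that flattens $\Omega_{\eta^\flat}$ is uniformly bi-Lipschitz. The composition of $\phi_c$ with it differs from $f_c$ by a function whose gradient is $O(|\zeta^\flat|+|\zeta_x^\flat|)$. Hence $\|W\|^2$ is comparable to $\|\zeta^\flat\|_{H^1}^2+\iint_{\Omega_{\eta^\flat}}|\nabla(\phi-\phi_c)|^2$. For small $\ell$ this gives
\begin{equation}\label{equiv}
\|W\|\lesssim d,\qquad d^2\lesssim\|W\|^2+\rho+\int F(\zeta_x).
\end{equation}
The integrand of $\cS_c$ is smooth in $(\eta,\eta_x)$ and is a polynomial of degree two in $\nabla f$. Since $\|\zeta^\flat\|_{W^{1,\infty}}\le2\ell$ and $\nabla f_c$ is bounded, Taylor's formula gives
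\begin{equation}\label{tay}
\begin{aligned}
\cS_c(u^\flat)-\cS_c(Q_c)&=\tfrac12\Lambda(W)+O(\ell d^2),\\
I(u^\flat)-I(Q_c)&=I'(Q_c)W+O(d^2).
\end{aligned}
\end{equation}

\noindent{\it Step 3: the part that was removed.} By \eqref{stokes} in $\mathcal O$ with $\Theta=y$,
\begin{equation}\label{Iflat}
|I(u)-I(u^\flat)|=\Bigl|\iint_{\mathcal O}\phi_x\Bigr|\le(|\mathcal O|\rho)^{1/2}\lesssim\sqrt\ell\,d^2 .
\end{equation}
Let $P(x,r)=F(\eta_c'+r)-F(\eta_c')-F'(\eta_c')r$. Uniformly in $x$, this function is comparable to $F(r)$ and equals $\frac12F''(\eta_c')r^2+O(|r|^3)$. Both $\int(\eta^2-(\eta^\flat)^2)$ and, after an integration by parts, $\int F'(\eta_c')(\zeta-\zeta^\flat)_x$ are $O(|\mathcal O|)$. Therefore
\begin{equation}\label{Sflat}
\cS_c(u)-\cS_c(u^\flat)=\frac\rho2+\beta D'+O(\sqrt\ell\,d^2),\qquad D'=\int\bigl(P(x,\zeta_x)-P(x,\zeta_x^\flat)\bigr).
\end{equation}
Since $|D'|\lesssim d^2$, \eqref{equiv}--\eqref{Sflat} prove \eqref{up}.

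We have two lower bounds on $D'$. First, \eqref{tr} with $\omega=\frac12F''(\eta_c')$ and \eqref{huber} give $D'\ge-C\sqrt\ell\,d^2$. Second, $D'\ge C^{-1}\int F(\zeta_x)-C\|W\|^2$. We take a convex combination, giving the second bound a fixed weight so small that its last term is absorbed by \eqref{coer}. Note also that
$$
I'(Q_c)W=I(u)-I(Q_c)+O(d^2),\qquad\int\zeta^\flat\eta_c'=\int\zeta\eta_c'+O(d^2).
$$
Using \eqref{equiv}, we obtain, with $\kappa_2>0$ independent of $\ell$,
$$
\cS_c(u)-\cS_c(Q_c)\ge(\kappa_2-C\sqrt\ell-Cd^2)d^2-C\bigl(I(u)-I(Q_c)\bigr)^2-C\Bigl(\int\zeta\eta_c'\Bigr)^2 .
$$
Choosing first $\ell$ and then $\alpha_0$ small proves \eqref{low}. \qed

We go back to the value of $\ell$ fixed before \eqref{Delta}. We set $\cM_1=I$, $\cM_{N+1}=0$, $\chi_1=1$, $\chi_{N+1}=0$, $m_1=-\infty$, $m_{N+1}=+\infty$, and
$$
I_j=\cM_j-\cM_{j+1},\qquad E_*(t)=\sum_{j=2}^N\int g_je .
$$
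Write $d(t)^2=\int\varrho(t,x)\,dx$, where $\varrho$ is the density in \eqref{dist}. Since $e\lesssim\varrho+\sum_ie^{-\gamma|x-x_i|}$, \eqref{gap} gives
\begin{equation}\label{Estar}
E_*(t)\lesssim\sum_{j=2}^N\int g(x-m_j(t))\varrho(t,x)\,dx+e^{-\gamma L}\lesssim d(t)^2+e^{-\gamma L}.
\end{equation}

\begin{lem}\label{cut}
For each $t\in[0,t_0]$ there exist states $u^j=(\eta^j,\phi^j)$, $j=1,\dots,N$, such that
\begin{equation}\label{c1}
\Bigl|H(u)-\sum_jH(u^j)\Bigr|+\sum_j|I_j-I(u^j)|\lesssim E_*,\qquad\Bigl|\int(\eta^j-\eta_j)\eta_j'\Bigr|\lesssim e^{-\gamma L}.
\end{equation}
Moreover, the distances $d_j$ from $u^j$ to $Q_{c_j}(\cdot-x_j)$ satisfy
\begin{equation}\label{c2}
\sum_jd_j^2\lesssim d^2+e^{-\gamma L},\qquad d^2\lesssim\sum_jd_j^2+E_*+e^{-\gamma L}.
\end{equation}
\end{lem}
{\it Proof.} We take $u^j=u$ for $m_j+2\le x\le m_{j+1}-2$. We describe $u^j$ to the left of this interval when $j\ge2$; the construction on the right is symmetric. Let $a$ be the mean of $\bar\phi$ over $[m_j+1,m_j+2]$. We set
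$$
(\eta^j,\phi^j)=\begin{cases}\bigl(\eta,\ a+(x-m_j-1)(\phi-a)\bigr)&\text{if }m_j+1\le x\le m_j+2,\\ \bigl((x-m_j)\eta,\ a\bigr)&\text{if }m_j\le x\le m_j+1,\\ (0,\ a)&\text{if }x\le m_j .\end{cases}
$$
Since $|\bar\phi_x|^2+\sup_y|\phi-\bar\phi|^2\lesssim e$, the energy of $u^j$ over $[m_j,m_j+2]$ is at most $C\int_{m_j}^{m_j+2}e\lesssim E_*$. This proves the estimate on $H$.

We turn to the momentum. By \eqref{poinc}, the correction terms in $\cM_j$ and $\cM_{j+1}$ are $O(E_*)$. Let $\theta_j$ be the piecewise affine cutoff that equals $1$ on $[m_j+3,m_{j+1}-3]$ and $0$ outside $[m_j+2,m_{j+1}-2]$. Then
$$
I_j-I(u^j)=\int(\chi_j-\chi_{j+1}-\theta_j)\eta\psi_x-\int(1-\theta_j)\eta^j\psi^j_x+O(E_*).
$$
In the second integral we may cut off the weight outside $[m_j-1,m_{j+1}+1]$, since $\eta^j$ is supported in $[m_j,m_{j+1}]$. Both weights and their derivatives are then bounded by $C\sum_ig_i$. So both integrals are $O(E_*)$ by Lemma \ref{mom}.

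On $[m_j+2,m_{j+1}-2]$, the densities of $d^2$ and $d_j^2$ are comparable up to the tails of the other waves. Outside this interval, the density of $d_j^2$ is controlled by the energy density of $u^j$ and the tail of the $j$th wave. Within distance $2$ of the points $m_j$, the density of $d^2$ is controlled by $e$ and the tails of the waves. By \eqref{gap}, all these tails contribute $O(e^{-\gamma L})$. With \eqref{Estar}, this proves \eqref{c2}. The last bound in \eqref{c1} follows in the same way from \eqref{orth}. \qed

\subsection{End of the proof of Theorem \ref{main}}\label{end}

Set $\ep=\delta+e^{-\gamma L}$, where $\gamma$ is now so small that all the exponential errors above are $O(\ep^2)$. Write $d=d(t_0)$ and
$$
\Sigma(t)=\sum_{j=1}^N\Bigl(\cS_{c_j}(u^j(t))-\cS_{c_j}(Q_{c_j})\Bigr).
$$
By \eqref{c2}, Lemma \ref{one} applies to each $u^j(t)$, after a translation, if $\alpha$ is small and $L_0$ is large. Together with \eqref{Estar}, it gives
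\begin{equation}\label{e1}
|\Sigma(0)|+E_*(0)\lesssim\ep^2,\qquad|\Sigma(t_0)|+E_*(t_0)\lesssim d^2+\ep^2 .
\end{equation}
From \eqref{c1}, \eqref{abel} and the conservation of $H$ and $I$, we then get
\begin{equation}\label{e2}
\Sigma(t_0)+\sum_{j=2}^N(c_j-c_{j-1})\Delta_j=O\bigl(\ep^2+E_*(t_0)\bigr).
\end{equation}
Now $c_j>c_{j-1}$, and $\Delta_j\ge-C\ep^2$ by \eqref{Delta}. Hence \eqref{e1} and \eqref{e2} yield both
\begin{equation}\label{e3}
\Sigma(t_0)\le C\bigl(\ep^2+E_*(t_0)\bigr)\qquad\text{and}\qquad|\Delta_j|\lesssim d^2+\ep^2 .
\end{equation}
By \eqref{up} and \eqref{c1}, $I_j(0)=I(Q_{c_j})+O(\ep)$. The bound on the $\Delta_j$ thus gives
$$
|I(u^j(t_0))-I(Q_{c_j})|\lesssim\ep+d^2 .
$$
We insert this into \eqref{low} and sum over $j$. Using \eqref{c1}, \eqref{c2} and the first part of \eqref{e3}, we obtain
\begin{equation}\label{e4}
d^2\le C\bigl(\ep^2+d^4+E_*(t_0)\bigr).
\end{equation}

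This holds for every shift $|s|\le L/8$, and only $E_*(t_0)$ depends on $s$. Since $g$ is integrable, the first inequality in \eqref{Estar} shows that the mean of $E_*(t_0)$ over these shifts is at most $C(d^2/L+\ep^2)$. Averaging \eqref{e4}, we arrive at
$$
d^2\le C\ep^2+C(\alpha^2+L^{-1})\,d^2 ,
$$
where $C$ is independent of $\alpha$, $\delta$, $L$ and $t_0$. For $\alpha$ small and $L_0$ large, this gives $d\lesssim\ep$. With \eqref{speed}, we have proved \eqref{goal}.

Therefore \eqref{boot} and \eqref{goal} hold for every $t_0<T$, and \eqref{concl} follows from \eqref{speed}. Finally, we take $s=0$ in \eqref{Delta} and \eqref{e3} and let $t_0\to T$. This gives \eqref{decay}. \qed

\begin{thebibliography}{99}
\bibitem{Al} T. Alazard, Stabilization of the water-wave equations with surface tension, Ann. PDE 3 (2017).
\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, On the water-wave equations with surface tension, Duke Math. J. 158 (2011).
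\bibitem{AIT1} T. Alazard, M. Ifrim and D. Tataru, A Morawetz inequality for water waves, Amer. J. Math. 144 (2022).
\bibitem{AIT2} T. Alazard, M. Ifrim and D. Tataru, A Morawetz inequality for gravity-capillary water waves at low Bond number, Water Waves 3 (2021).
\bibitem{AZ} T. Alazard and C. Zuily, Virial theorems and equipartition of energy for water waves, preprint (2023).
\bibitem{AK} C. J. Amick and K. Kirchg\"assner, A theory of solitary water-waves in the presence of surface tension, Arch. Ration. Mech. Anal. 105 (1989).
\bibitem{BO} T. B. Benjamin and P. J. Olver, Hamiltonian structure, symmetries and conservation laws for water waves, J. Fluid Mech. 125 (1982).
\bibitem{BGS} F. B\'ethuel, P. Gravejat and D. Smets, Stability in the energy space for chains of solitons of the one-dimensional Gross--Pitaevskii equation, Ann. Inst. Fourier 64 (2014).
\bibitem{Bu} B. Buffoni, Existence and conditional energetic stability of capillary-gravity solitary water waves by minimisation, Arch. Ration. Mech. Anal. 173 (2004).
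\bibitem{CW} R. M. Chen and S. Walsh, Orbital stability of internal waves, Comm. Math. Phys. 391 (2022).
\bibitem{EM} K. El Dika and L. Molinet, Stability of multi antipeakon-peakons profile, Discrete Contin. Dyn. Syst. Ser. B 12 (2009).
\bibitem{GSS} M. Grillakis, J. Shatah and W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987).
\bibitem{GW} M. D. Groves and E. Wahl\'en, Existence and conditional energetic stability of solitary gravity-capillary water waves with constant vorticity, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).
\bibitem{La} D. Lannes, The Water Waves Problem: Mathematical Analysis and Asymptotics, Amer. Math. Soc., 2013.
\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations, Comm. Math. Phys. 231 (2002).
\bibitem{Mi} A. Mielke, On the energetic stability of solitary water waves, Phil. Trans. R. Soc. Lond. A 360 (2002).
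\bibitem{MRT} M. Ming, F. Rousset and N. Tzvetkov, Multi-solitons and related solutions for the water-waves system, SIAM J. Math. Anal. 47 (2015).
\bibitem{RT} F. Rousset and N. Tzvetkov, Transverse instability of the line solitary water-waves, Invent. Math. 184 (2011).
\bibitem{SWZ} G. Slease, S. Walsh and R. Zhong, Existence and stability of capillary-gravity wave-borne vortices, arXiv:2609.29791.
\bibitem{Za} V. E. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, J. Appl. Mech. Tech. Phys. 9 (1968).
\end{thebibliography}
\end{document}
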